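\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\fy}{\varphi}
\newcommand{\lec}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\myproof}{\noindent{\bf Proof.}\ }
\newcommand{\myendproof}{\quad$\square$\medskip}

\begin{document}

\title{Global attraction to vortices\\ for the equivariant Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the large time behavior of solutions of the planar Gross-Pitaevskii equation which have the rotational symmetry of a vortex. We prove, for every degree and for data of any size, that each solution of finite renormalized energy converges locally in space to the vortex, up to a phase, and that its excess energy leaves every subsonic cone in time average. The proof rests on a new monotonicity formula.
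\end{abstract}

\section{Introduction}

The Gross-Pitaevskii equation for $\psi(t,x):\R\times\R^d\to\C$,
\begin{equation}\label{GP}
 i\p_t\psi=-\Delta\psi+(|\psi|^2-1)\psi,\qquad |\psi|\to1\quad(|x|\to\infty),
\end{equation}
describes a superfluid with unit density at infinity. For $d=2$ it has a static {\em vortex} $V_n=e^{in\theta}f(r)$ of each degree $n\in\Z$. Here $(r,\theta)$ are polar coordinates, $V_0=1$ is the vacuum, and for $n\ne0$ the profile $f$ is the increasing solution of
\begin{equation}\label{ODE}
 f''+\frac{f'}r-\frac{n^2}{r^2}f=(f^2-1)f,\qquad f(0)=0,\quad f(\infty)=1.
\end{equation}

Gustafson, Nakanishi and Tsai \cite{GNT1} drew attention to the long time dynamics of \eqref{GP}, and in particular to the stability of its vortices. They began with the vacuum, and proved that its small perturbations scatter when $d\ge4$. Later they constructed dispersive solutions from final data for $d=2,3$ \cite{GNT2}, and proved scattering of small localized data for $d=3$ \cite{GNT3}. Guo, Hani and Nakanishi \cite{GHN} treated radial data of small energy for $d=3$, and conjectured that smallness is unnecessary in the radial class.

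As for the vortices, $V_{\pm1}$ is orbitally stable \cite{GPS}, and the linearized flow has been analyzed in \cite{WX,CGP,LSS}. Asymptotic stability is known for the degree one vortex of the abelian Yang-Mills-Higgs model \cite{LPPSS}, and for the dark solitons of \eqref{GP} on the line \cite{BGS,HM}. All these stability theorems concern small perturbations.

Our aim is to show that $V_n$ attracts {\em all} solutions of finite energy which share its symmetry. Call a function on $\R^2$ {\em equivariant} if it is $e^{in\theta}$ times a radial function, and let
\[
 \E_n:=\{\psi\in H^1_{loc}(\R^2)\ \text{equivariant}:\ \p_r\psi\in L^2,\ |\psi|^2-1\in L^2\}.
\]
The energy in excess of the vortex is
\begin{equation}\label{energy}
 E(\psi):=\int_{\R^2}e(\psi)\,dx,\qquad
 e(\psi):=\Big|\p_r\psi-\frac{f'}f\psi\Big|^2+\frac12(|\psi|^2-f^2)^2.
\end{equation}
It is the integral of the difference between the Ginzburg-Landau energy densities of $\psi$ and $V_n$ (see \eqref{gs} below), and it vanishes only when $\psi=e^{i\gamma}V_n$ for some $\gamma\in\R$. Each $\psi_0\in\E_n$ generates a unique solution in $\psi_0+C(\R;H^1)$, and $E$ is conserved (Lemma \ref{cauchy}). Let $B_R:=\{|x|<R\}$.

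\begin{theorem}[Global attraction]\label{main}
Let $n\in\Z$ and $0<E_0<\infty$. Let $\psi$ be the solution of \eqref{GP} with $\psi(0)\in\E_n$ and $E(\psi(0))\le E_0$.

(i) For all $R\ge1$,
\begin{equation}\label{LED}
 \int_\R\int_{B_R}e(\psi)\,dx\,dt\le C(n,E_0)\,R.
\end{equation}

(ii) There is a real $\gamma\in C^1(\R)$ with $\dot\gamma\in L^2(\R)$ such that $e^{-i\gamma}\psi-V_n\in L^2(\R;H^1(B_R))$ for every $R$, and
\begin{equation}\label{conv}
 \|\psi(t)-e^{i\gamma(t)}V_n\|_{H^s(B_R)}+\big\||\psi(t)|^2-|V_n|^2\big\|_{L^p(\R^2)}\to0\qquad(t\to\pm\infty)
\end{equation}
for all $R<\infty$, $s<1$ and $2<p<\infty$.

(iii) For every $0<c<\sqrt2$,
\begin{equation}\label{cone}
 \int_{|t|>1}\int_{|x|<c|t|}e(\psi)\,dx\,\frac{dt}{|t|}\le C(n,E_0,c).
\end{equation}
\end{theorem}

In particular, $\E_n$ contains no breather: a solution which is periodic or almost periodic in time up to a phase is a vortex. The number $\sqrt2$ is the speed of sound. The symmetry cannot be dropped, since the subsonic traveling waves of \cite{BSa} violate \eqref{cone}. The case $n=0$ is a planar counterpart, at the level of local decay, of the conjecture in \cite{GHN}. We do not claim that $\gamma(t)$ converges, that \eqref{conv} holds with $s=1$, or that the escaping radiation is asymptotically linear.

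The obstacle for large data is that the usual Morawetz identity \cite{LS} contains the pressure $(|\psi|^4-1)/2$, which has no sign. Near the vacuum one can remove its linear part by using the phase of $\psi$. A large solution, however, may vanish on whole circles, as ring dark solitons do \cite{KY}, and then it has no phase.

We use instead a functional with three derivatives. Putting $h=|\psi|^2-f^2$, we find for smooth, localized perturbations of any size that
\begin{equation}\label{formal}
 \frac d{dt}\,\mathrm{Re}\int_{\R^2}\Big(\frac i2h\psi-\p_t\psi\Big)\,r\,\overline{\Big(\p_r\psi-\frac{f'}f\psi\Big)}\,dx
 \ \ge\ \frac1{12}\int_{\R^2}\big(|\p_t\psi|^2+h^2\big)\,dx.
\end{equation}
The density is modeled on the third order invariant of the integrable equation on the line \cite{ZS,BGSS}. In the plane it is not conserved, but the weight in \eqref{formal} turns the worst indefinite terms into exact derivatives. The sign of the rest follows from two inequalities for $f$.

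The functional is not bounded by the energy, so we must truncate it in space and regularize it in time. The resulting errors are controlled by lower order identities far from the origin, where the phase does exist. Here we borrow the localized momentum of \cite{BGS} and the virial approach to local decay of \cite{KMM}. For small perturbations of dark solitons, a momentum identity is coupled with a regularized virial identity in \cite{HM}. The factorization $\psi=V_nw$ used below comes from \cite{LM}, and \eqref{cone} is a propagation estimate of the type introduced in \cite{SS}.

Section 2 treats the profile and the energy space. We derive the monotonicity formula in Section 3 and the exterior estimates in Section 4, and combine them in Section 5.

\section{Vortex profile and energy space}

By reflection we may assume $n\ge0$, and we write $V=V_n$. A prime denotes $\p_r$, and $\ip ab:=\mathrm{Re}(a\bar b)$ for $a,b\in\C$. The constants in $\lec$ and $O(\cdot)$ depend only on $n$ and $E_0$.

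\subsection{Inequalities for the profile}
We recall from \cite{CEQ,HH} that for $n\ge1$ we have $0<f<1$ and $f'>0$ on $(0,\infty)$, that $r^{-n}f$ is a smooth positive function of $r^2$ up to $r=0$, and that $1-f=O(r^{-2})$ and $f'=O(r^{-3})$ at infinity. Define
\[
 g:=f^2,\qquad y:=\frac{rf'}f,\qquad z:=-\frac{y'}r,\qquad q:=(1+2y)z+(1+y)g-1.
\]
Then $1-g$ and $y$ are $O(r^{-2})$ at infinity. From \eqref{ODE} and one differentiation we get
\begin{equation}\label{yz}
 rg'=2yg,\qquad r^2z=y^2-n^2+r^2(1-g),\qquad rz'=2yz-2q.
\end{equation}
In particular $(z/g)'=-2q/(rg)$, and $z\to0$ at infinity.

\begin{lemma}\label{profile}
We have $0\le y\le n$, $0\le z\le1-g$ and $q\ge0$.
\end{lemma}
\myproof
If $n=0$ then $y=z=q=0$. Let $n\ge1$. Then $y>0$, $y(0)=n$, and \eqref{yz} gives $z(0)=1/(n+1)$ and $q(0)=n/(n+1)$. Put $\ell:=1-(1+y)g$ and $b:=2y(1+y)-r^2z$. By \eqref{yz},
\[
 (r^2gz)'=2rg\ell,\qquad r\ell'=-gb.
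\]
Suppose that $z$ has a first zero $r_1$. Then $\ell(r_1)\le0$, and $\ell'<0$ wherever $z\le0$. Hence $\ell$ and $z$ become negative after $r_1$ and remain so. Thus $y$ is positive and increasing on $(r_1,\infty)$, which contradicts $y\to0$. So $z>0$. It follows that $y\le n$, and then $z\le1-g$ by \eqref{yz}.

Next put $\lambda:=2z/(g+2z)\in(0,1)$ and $a:=b-\lambda y$. Again by \eqref{yz},
\[
 (r^2g^2q)'=rg^2(g+2z)a,\qquad b'=r\big(2q-(4+6y)z\big).
\]
Wherever $q\le0$ we have $(z/g)'\ge0$, hence $\lambda'\ge0$, and so
\[
 a'=b'-\lambda'y+\lambda rz\le-3rz<0.
\]
If $q$ has a first zero $r_1$, then $a(r_1)\le0$, so $a$ and $q$ are negative on $(r_1,\infty)$. Then $z/g$ is positive and increasing there, which contradicts $z\to0$.
\myendproof

\subsection{The Cauchy problem}
For an equivariant $\psi$ we use the notation
\[
 \D:=\p_r-\frac yr,\qquad L:=\Delta+1-g,\qquad h:=|\psi|^2-g,\qquad \chi:=L\psi-h\psi.
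\]
Thus \eqref{GP} reads $\p_t\psi=i\chi$, and $e=|\D\psi|^2+h^2/2$. For equivariant $v$, \eqref{yz} gives
\begin{equation}\label{gs}
 Lv=\frac{(rf\D v)'}{rf},\qquad |\nabla v|^2=|\D v|^2+(1-g)|v|^2+\frac{(y|v|^2)'}r.
\end{equation}
If $n\ge1$ and $v\in H^1_{loc}$, then $|v|/r\le|\nabla v|$, so $v$ vanishes at the origin and $\|v\|_{L^\infty(B_1)}\lec\|\nabla v\|_{L^2(B_1)}$. Hence the last term in \eqref{gs} produces no boundary term at $r=0$. For equivariant $v\in H^1$ and $\psi\in\E_n$ we therefore have
\begin{equation}\label{form}
 |\D v|\le2|\nabla v|,\qquad \|v\|_{H^1}\lec\|\D v\|_2+\|v\|_2,\qquad \int\ip{L\psi}v\,dx=-\int\ip{\D\psi}{\D v}\,dx.
\end{equation}
The last identity follows from the density of $C_0^\infty(\R^2\setminus0)$ in $H^1$.

We will use Hardy's inequality in the form
\begin{equation}\label{hardy}
 \int_0^\infty\omega\,m^2\,r\,dr\le\int_0^\infty\omega\,a^2\,r\,dr,\qquad m(r):=\frac1{r^2}\int_0^ra(s)\,s\,ds,
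\end{equation}
for real $a$ and nonincreasing $\omega\ge0$. For $\omega=1_{[0,R]}$ it follows by integrating $(r^2m^2)'=2r(ma-m^2)$, and the general case is a superposition of these.

Let $\Psi(r):=1+r^{-1/8}$. Every $\psi\in\E_n$ with $E(\psi)\le E_0$ satisfies
\begin{equation}\label{bounds}
 |\psi|\lec\Psi,\qquad |h|\lec r^{-1/2}\quad(r\ge1),\qquad \|\nabla\psi\|_{L^2(B_R)}^2\lec R\quad(R\ge1).
\end{equation}
Indeed, $w=\psi/V$ satisfies $\int_r^{r+1}\big(|w'|^2+(|w|^2-1)^2\big)ds\lec1/r$ for $r\ge1$. So $w$ is bounded there, and the Sobolev inequality on $[r,r+1]$ gives the bound on $h$. The gradient bound follows by integrating \eqref{gs}, and it implies $|\psi|\lec1+|\log r|^{1/2}$ for $r\le1$.

The next lemma is essentially known \cite{BSm,Ge,GPS}. We recall the argument.

\begin{lemma}\label{cauchy}
For $\psi_0\in\E_n$, \eqref{GP} has a unique solution $\psi\in\psi_0+C(\R;H^1)$ with $\psi(0)=\psi_0$. It stays in $\E_n$ and conserves $E$. It can be approximated in $H^1$, locally uniformly in time, by smooth equivariant solutions.
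\end{lemma}
\myproof
By \eqref{bounds}, $\psi_0/V$ has a real phase for large $r$, with gradient in $L^2$. Extend it inward as a constant and mollify it, to get a radial $\phi$ with $\nabla\phi\in H^\infty$. Then $U:=e^{i\phi}V$ has bounded derivatives, $\psi_0-U\in H^1$, and $\Delta U-(|U|^2-1)U\in H^\infty$. The equation for $v=\psi-U$ is $H^1$ subcritical. The standard Strichartz argument \cite{K} gives local existence for a time depending on $\|v(0)\|_{H^1}$, uniqueness, continuous dependence and persistence of regularity.

Uniqueness preserves equivariance. For smooth solutions $\frac d{dt}E=-2\int\ip\chi{\p_t\psi}dx=0$, so $E$ is conserved in general. Finally \eqref{form} and \eqref{bounds} give $\|v\|_{H^1}\le C(1+\|v\|_2)$ and $|\frac d{dt}\|v\|_2^2|\le C\|v\|_{H^1}$. Hence the solution is global.
\myendproof

\section{Monotonicity formula}

For an equivariant $\psi$ we define, with $h_+=\max(h,0)$,
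\begin{align*}
 M&:=\ip{i(\tfrac12h\psi-\chi)}{\D\psi},\\
 K&:=2|\chi|^2+h\ip\psi\chi+\tfrac12(2-g+yg+2yz)h^2+2q|\D\psi|^2,\\
 \Phi&:=r\big(r\ip\chi{\D\psi}\big)'+2yr\ip\chi{\D\psi}\\
 &\qquad-r^2\Big[2|\chi|^2+\tfrac32h\ip\psi\chi+2\ip{i\psi}{\D\psi}^2-(\tfrac12g+z)\big(|\D\psi|^2-\tfrac12h^2\big)\Big],\\
 \Phi_+&:=2rh_+\ip\psi{\D\psi}+yh_+^2.
\end{align*}
The following is the pointwise form of \eqref{formal}.

\begin{theorem}\label{mono}
(i) Every smooth equivariant solution of \eqref{GP} satisfies
\begin{equation}\label{law}
 \p_t(r^2M)=\Phi'+rK\qquad(r>0).
\end{equation}
(ii) Every equivariant $\psi\in H^2_{loc}(\R^2\setminus0)$ satisfies, almost everywhere,
\begin{equation}\label{coer}
 rK\ge\frac r{12}\big(|L\psi|^2+|\chi|^2+h^2\big)-\frac12\Phi_+'.
\end{equation}
\end{theorem}
\myproof
(i) Write $\psi=Vw$ and $\chi=V\xi$. Put $A:=rg$ and $D_ka:=A^{-k}(A^ka)'$, so that $D_2\ip ab=\ip{D_1a}b+\ip a{D_1b}$. Define
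\begin{equation}\label{hydro}
 \rho:=|w|^2,\quad\eta:=\rho-1,\quad j:=\ip{iw}{w'},\quad\mu:=\ip w\xi,\quad T:=\ip\xi{w'},\quad S:=-\ip{i\xi}{w'}.
\end{equation}
Then $\D\psi=Vw'$, $h=g\eta$ and $M=g(S+\frac12g\eta j)$, and the equation becomes
\[
 \p_tw=i\xi,\qquad \xi=D_1w'-g\eta w.
\]
It gives directly
\begin{equation}\label{basic}
\begin{aligned}
 &\p_t\eta=-2D_1j,&&\p_tj=\mu'-2T,\\
 &2T=D_2|w'|^2-\tfrac12g(\eta^2)',\qquad&&\mu=\tfrac12D_1\eta'-|w'|^2-g\eta\rho.
\end{aligned}
\end{equation}
In particular $j\p_t\eta=-D_2(j^2)$. Since $i\p_t\xi=-D_1\xi'+g\eta\xi-igw\,\p_t\eta$, we have
\[
 \p_tS=\ip{D_1\xi'}{w'}-g\eta T-gD_2(j^2)-\ip\xi{\xi'}.
\]
Here $\ip{D_1\xi'}{w'}=D_2\ip{\xi'}{w'}-\ip{\xi'}{\xi+g\eta w}$ and $\ip{\xi'}w=\mu'-T$. Therefore
\begin{equation}\label{St}
 \p_tS=D_2\ip{\xi'}{w'}-gD_2(j^2)-(|\xi|^2)'-g\eta\mu'.
\end{equation}
Expanding $\xi$ and $w'$ along $w$ and $iw$, and using $\p_t\eta=-2\ip\xi{iw}$, we get $2\rho T=\mu\eta'-j\p_t\eta$. Hence
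\begin{equation}\label{etaj}
 \p_t(\eta j)=j\p_t\eta+\eta\mu'-2\rho T+2T=-2D_2(j^2)+\eta\mu'-\mu\eta'+2T.
\end{equation}
Combining \eqref{St} and \eqref{etaj}, we obtain
\begin{equation}\label{Mt}
 \p_t(r^2M)=\frac1g\big(A^2\ip{\xi'}{w'}\big)'-2(A^2j^2)'-r^2g(|\xi|^2)'-\frac12r^2g^2(\eta\mu)'+A^2T.
\end{equation}
The first term on the right is $(rA\ip{\xi'}{w'})'+2yA\ip{\xi'}{w'}$, and
\[
 A\ip{\xi'}{w'}=(AT)'-A(|\xi|^2+g\eta\mu).
\]
After writing $2y(AT)'=(2yAT)'+2rzAT$, the undifferentiated terms in $T$ add up to
\[
 2\kappa A^2T=\kappa\big(A^2|w'|^2\big)'-\tfrac12\kappa r^2g^3(\eta^2)',\qquad\kappa:=\frac12+\frac zg.
\]
Now move the remaining derivatives onto the coefficients. The exact derivatives sum to $\Phi'$, and what is left is
\[
 \big[(r^2g)'-2yA\big]|\xi|^2+\big[\tfrac12(r^2g^2)'-2yAg\big]\eta\mu-\kappa'A^2|w'|^2+\tfrac12(\kappa r^2g^3)'\eta^2.
\]
By \eqref{yz}, the two brackets equal $2rg$ and $rg^2$, while $-\kappa'A^2=2qrg$ and $(\kappa r^2g^3)'=rg^2(2-g+yg+2yz)$. So this expression is $rK$.

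(ii) Lemma \ref{profile} gives $K\ge2|\chi|^2+h\ip\psi\chi+\frac12(1+z)h^2$. Where $h\le0$ we have $|\psi|\le1$, so that $K\ge|\chi|^2+h^2/4$ and $|L\psi|^2\le2|\chi|^2+2h^2$. Also $\Phi_+'=0$ almost everywhere on that set, so \eqref{coer} holds there.

Where $h>0$ we use the identity
\[
 2|\chi|^2+h\ip\psi\chi=|\chi|^2+|L\psi|^2-h\ip\psi{L\psi}.
\]
We have $r\ip\psi{L\psi}=\frac12(A\eta')'-A|w'|^2$ and $A\eta'=rh'-2yh=2r\ip\psi{\D\psi}$. Hence
\[
 -rh_+\ip\psi{L\psi}\ge-\tfrac12(h_+A\eta')'+\tfrac12h_+'(rh'-2yh)\ge-\tfrac12\Phi_+'-\tfrac12rzh_+^2,
\]
and \eqref{coer} follows.
\myendproof

We need a localized version for approximate solutions. For an equivariant $u$, with $h$ and $\chi$ computed from $u$, let
\[
 Z(u):=|Lu|^2+|\chi|^2+(1+r^{-2})|\D u|^2+(1+yr^{-2})h^2.
\]
If $u\in H^2(B_R)$, then $rf\D u$ has a limit at $r=0$ along each ray by \eqref{gs}, and this limit is zero because $\D u\in L^2$. As $f$ is nondecreasing, we get $r|\D u|\le\int_0^r|Lu|\,s\,ds$. So \eqref{hardy} yields
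\begin{equation}\label{hardy2}
 \|r^{-1}\D u\|_{L^2(B_R)}\le\|Lu\|_{L^2(B_R)}.
\end{equation}
Together with the remark after \eqref{gs}, this bounds $\int_{B_R}Z(u)\,dx$ in terms of $R$, $\|u\|_{H^1(B_R)}$ and $\|Lu\|_{L^2(B_R)}$.

\begin{lemma}\label{approx}
Let $I$ be a compact interval, and let $u\in C^1(I;H^2_{loc}(\R^2)\cap H^3_{loc}(\R^2\setminus0))$ be equivariant with $|u|\lec\Psi$. Define $F$ by $\p_tu=i\chi(u)-iF$. Then for $R\ge1$,
\begin{align*}
 \int_I\int_{B_R}e(u)\lec{}& R^3\sup_I\int_{B_{2R}}Z(u)+R^2\int_I\int_{B_{2R}\setminus B_R}Z(u)\\
 &+R^6\int_I\int_{B_{2R}}\big(|F|^2+r^2|\nabla F|^2\big).
\end{align*}
\end{lemma}
\myproof
Take $0\le\beta\le1$ supported in $[\epsilon,2R]$, equal to $1$ on $[2\epsilon,R]$, with $r|\beta'|+r^2|\beta''|\lec1$. Put $\mathcal M(u):=\int\beta r^2M\,dr$, and let $\|\cdot\|$ be the norm of $L^2(B_{2R})$. Clearly $|\mathcal M(u)|\lec R\int_{B_{2R}}Z(u)$. The differential of $\mathcal M$ in an equivariant direction $v$ is
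\[
 d\mathcal M(u)v=\int\beta\Big[\ip{i(\tfrac12hu-\chi)}{r\D v}+\ip{-i\Delta v+O(\Psi^2|v|)}{r\D u}\Big]r\,dr.
\]
We integrate $\Delta v$ by parts once. Since $(r\D u)'=rLu-y\D u$, we have $|\nabla(\beta r\D u)|\lec r|Lu|+|\D u|$. Using \eqref{hardy2} and $hu=Lu-\chi$, we obtain
\begin{equation}\label{dM}
 |d\mathcal M(u)v|\lec R^2\big(\|Lu\|+\|\chi\|\big)\big(\|v\|+\|r\nabla v\|\big).
\end{equation}

The proof of \eqref{law} is a computation at fixed time. It shows that
\[
 d\mathcal M(u)(i\chi)=\int(\beta rK-\beta'\Phi)\,dr
\]
for smooth $u$, and so by density for $u\in H^3_{loc}(\R^2\setminus0)$. We insert \eqref{coer}. All terms of $\Phi$ and $\Phi_+$ are $O(r^2Z)$, except $r(r\ip\chi{\D u})'$, which we integrate by parts once more. Thus
\[
 d\mathcal M(u)(i\chi)\ge\frac1{12}\int\beta\big(|Lu|^2+|\chi|^2+h^2\big)r\,dr-C\int\big(r|\beta'|+r^2|\beta''|\big)Z(u)\,r\,dr.
\]
Integrate $\frac d{dt}\mathcal M(u)=d\mathcal M(u)(i\chi-iF)$ over $I$ and let $\epsilon\to0$. The contribution of $\epsilon<r<2\epsilon$ vanishes in the limit, since $Z(u)$ is integrable. Denote $X:=\int_I\int_{B_R}(|Lu|^2+|\chi|^2+h^2)$ and $X_1:=\int_I\int_{B_{2R}\setminus B_R}Z(u)$. By \eqref{dM},
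\[
 X\lec R\sup_I\int_{B_{2R}}Z(u)+X_1+R^2(X+X_1)^{1/2}\Big(\int_I\big(\|F\|^2+\|r\nabla F\|^2\big)dt\Big)^{1/2}.
\]
We absorb $X^{1/2}$ into the left side, and note that $\int_I\int_{B_R}e(u)\le R^2X$ by \eqref{hardy2}.
\myendproof

\section{Exterior estimates}

From now on $\psi$ is the solution in Theorem \ref{main}, $e=e(\psi)$, and we use the notation \eqref{hydro}. By \eqref{bounds} there is $R_0=R_0(n,E_0)\ge1$ such that $|\eta|\le1/2$ for $r\ge R_0$. In that region $|\eta|\lec r^{-1/2}$, and
\[
 P:=|w'|^2+\tfrac12\eta^2+\tfrac12\eta'^2
\]
is comparable to $e$. Moreover $w=\sqrt\rho\,e^{i\phi}$ there, with $\phi$ real and continuous, $\phi'=j/\rho$ and $\p_t\phi=\mu/\rho$. We also introduce the excess mass
\[
 N(t,r):=\int_0^rh(t,s)\,s\,ds,\qquad m:=N/r^2.
\]
Then $|N|\lec r$, and the continuity equation on $\R^2$ gives $\p_tN=-2Aj$.

\begin{lemma}
Let $\beta(r)$ be smooth and supported in $r\ge R_0$. Put $\tilde\beta:=|\beta|+r|\beta'|+r^2|\beta''|$, and assume that $r\tilde\beta$ is bounded. Then
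\begin{align}
 \frac d{dt}\int\beta r^2\frac{\eta j}\rho\,dr&=\int\Big[\beta(\eta^2+\eta'^2)+r\beta'P+O(\tilde\beta r^{-1/2}e)\Big]r\,dr,\label{I}\\
 \frac d{dt}\int\beta r^2\Big(\frac\eta\rho-\frac m2\Big)j\,dr&=\int\Big[(r\beta)'P+O\big(\tilde\beta r^{-1/2}(e+m^2)\big)\Big]r\,dr+\frac14\int\Big(\frac{\beta'}r\Big)'N^2dr.\label{II}
\end{align}
\end{lemma}
\myproof
By \eqref{hardy}, $e+m^2$ is bounded in $L^1(\R^2)$. So by dominated convergence and Lemma \ref{cauchy}, we may assume that $\beta$ has compact support and that $\psi$ is smooth.

Since $\p_t(j/\rho)=(\mu/\rho)'$, \eqref{basic} gives $\p_t(\eta j/\rho)=(\eta\mu/\rho)'-2T$, where
\begin{align*}
 \frac{\eta\mu}\rho&=\frac12D_1\Big(\frac{\eta\eta'}\rho\Big)-\frac{\eta'^2}{2\rho^2}-\frac\eta\rho|w'|^2-g\eta^2,\\
 2T&=\Big(|w'|^2-\frac g2\eta^2\Big)'+\frac{2+4y}r|w'|^2+\frac{yg}r\eta^2.
\end{align*}
Hence
\[
 \p_t\Big(\frac{\eta j}\rho\Big)=\frac12\Big(\frac{\eta\eta'}\rho\Big)''-\big(P+O(r^{-1/2}e)\big)'-\frac2r|w'|^2+O(r^{-3}e).
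\]
Integration against $\beta r^2$ gives \eqref{I}.

Similarly $\p_tj=(\frac12D_1\eta'-h+O(e))'+O(e/r)$. Since $(\beta N)'=\beta A\eta+\beta'N$ is $O(\tilde\beta r^{1/2})$, we get
\[
 -\frac d{dt}\int\beta Nj\,dr=\int\Big[2\beta Aj^2-\frac12\Big(\beta\eta+\frac{\beta'N}A\Big)'A\eta'-\beta rh^2-\beta'Nh+O(\tilde\beta r^{1/2}e)\Big]dr.
\]
The second term in the bracket is $-\frac12\beta A\eta'^2+O(\tilde\beta(e+m^2))$. Using $j^2=\rho|w'|^2-\eta'^2/4$ and $Nh=(N^2)'/(2r)$, the right side becomes
\[
 \int\Big[\beta\big(2|w'|^2-\eta^2-\eta'^2\big)+O\big(\tilde\beta r^{-1/2}(e+m^2)\big)\Big]r\,dr+\frac12\int\Big(\frac{\beta'}r\Big)'N^2dr.
\]
Adding half of this to \eqref{I} gives \eqref{II}.
\myendproof

Fix a compact time interval $I$, and put
\[
 G(R):=\int_I\int_{B_R}e\,dx\,dt\le|I|E_0.
\]
No constant below depends on $I$. We write $C_R$ for constants depending only on $n$, $E_0$ and $R$. The next lemma shows that if $G$ is very large, then most of it comes from a fixed disk.

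\begin{lemma}
There is $R_1=R_1(n,E_0)\ge1$ such that, with $G_0:=G(R_1)$, we have for all $R\ge1$
\begin{gather}
 G(R)\lec G_0+R,\qquad \int_I\int_{R_0}^\infty m^2\,dr\,dt\lec G_0+1,\label{ext1}\\
 \int_I\int_{B_R}(1+r)^{20}e\,dx\,dt\lec G_0+C_R.\label{ext2}
\end{gather}
\end{lemma}
\myproof
Let $\vartheta(r)$ be smooth and nondecreasing, equal to $0$ for $r\le R_0$ and to $1$ for $r\ge2R_0$. We use \eqref{II} with $\beta=\vartheta R/(r+R)$. The functional on the left is $O(R)$. For $r\ge2R_0$ we have $(r\beta)'=R^2/(r+R)^2$ and $(\beta'/r)'>0$. The weight
\[
 \omega_R:=(1+r)^{-1/2}R/(r+R)
\]
is decreasing, and $\omega_R\gtrsim1$ for $r\le2R_0$. Applying \eqref{hardy} to the errors containing $m$, we obtain
\begin{equation}\label{far}
 G(R)+\int_I\int_{2R_0}^\infty\Big(\frac{\beta'}r\Big)'N^2\,dr\,dt\lec R+\int_I\int\omega_Re\,dx\,dt.
\end{equation}
For $R_1\ge1$ let $\Gamma:=\sup_{R\ge1}G(R)/(G_0+R)$, which is finite. By dyadic decomposition, the last integral in \eqref{far} is at most
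\[
 G_0+\sum_{k\ge0}\omega_R(2^kR_1)\,\Gamma\,(G_0+2^{k+1}R_1)\lec G_0+R_1^{-1/2}\Gamma\,(G_0+R).
\]
Thus $\Gamma\lec1+R_1^{-1/2}\Gamma$, and a large $R_1$ gives the first bound in \eqref{ext1}. For the second, take $R=1$ in \eqref{far}, so that $(\beta'/r)'\gtrsim r^{-4}$, and use \eqref{hardy} for $r\le2R_0$.

We prove \eqref{ext2} with $20$ replaced by $k=0,\frac12,1,\dots,20$ in turn. The case $k=0$ is \eqref{ext1}. Let $k\ge1/2$ and, without loss of generality, $R\ge2R_0$. Choose $\beta\ge0$ equal to $\vartheta r^k$ for $r\le R$ and leveling off on $[R,2R]$. After that, let it decrease to zero so slowly in $\log r$ that $r|\beta'|+r^2|\beta''|\le1$. Then $\tilde\beta\lec r^k$ and $r\beta'\ge-1$ uniformly in $R$, and $\beta$ vanishes beyond a radius $R'$ depending only on $R$ and $k$. So \eqref{I} yields
\[
 \int_I\int_{B_R}(1+r)^ke\lec C_R+\int_I\int_{B_{R'}}(1+r)^{k-1/2}e\lec G_0+C_R,
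\]
where we used the induction hypothesis at radius $R'$.
\myendproof

\section{Proof of the main theorem}

By \eqref{ext1}, part (i) reduces to $G_0\lec1$. Let $R\ge R_1$ be large, and put
\[
 \tau:=R^{-11},\qquad\delta_s(t):=\psi(t+s)-\psi(t),\qquad\Sigma:=B_{4R}\setminus B_R.
\]
Notice that translating $I$ by at most $1$ changes the integral of $e$ over $I$, against a weight between $0$ and $1$, by at most $E_0$.

First we estimate $\delta_s$ in $L^2$. Let $0<\fy\le1$ be radial with $|\fy'|\le\fy$. By \eqref{form} and $\D\delta_s=\D\psi(t+s)-\D\psi(t)$, together with $\|\Psi\fy\delta_s\|_2\lec\|\fy\delta_s\|_{H^1}$, we have
\[
 \p_s\|\fy\delta_s\|_2^2=2\int\ip{i\chi(t+s)}{\fy^2\delta_s}\,dx\lec\|\fy\delta_s\|_2^2+\int\fy^2\big(e(t+s)+e(t)\big)dx.
\]
Gronwall's inequality gives, for $0\le s\le1$,
\begin{equation}\label{diff}
 \|\fy\delta_s(t)\|_2^2\lec\int_0^s\int\fy^2\big(e(t+s')+e(t)\big)dx\,ds'.
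\end{equation}
For $\fy=e^{-r/R}$, \eqref{ext1} gives $\int_I\int\fy^2e\lec G_0+R$. For $\fy=\exp(-\mathrm{dist}(r,[R,4R]))$ we get $\int_I\int\fy^2e\lec R^{-20}G_0+C_R$, using \eqref{ext2} on $R/2\le r\le5R$ and \eqref{ext1} elsewhere. Hence for $0\le s\le\tau$,
\begin{equation}\label{dL2}
 \int_I\int_{B_{4R}}|\delta_s|^2\lec\tau G_0+C_R,\qquad
 \int_I\int_\Sigma\big(\tau^{-1}|\delta_s|^2+e(t+s)\big)\lec R^{-20}G_0+C_R.
\end{equation}

Next we estimate $\nabla\delta_s$. Let $\NL(\psi):=(|\psi|^2-1)\psi$, and let $\zeta$ be a radial cut-off at scale $R$, equal to $1$ on $B_{2R}$ and supported in $B_{4R}$. Then $v:=\zeta\delta_s$ solves
\[
 i\p_tv+\Delta v=W:=\zeta\big[\NL(\psi(t+s))-\NL(\psi(t))\big]+2\nabla\zeta\cdot\nabla\delta_s+\delta_s\Delta\zeta,
\]
and the usual virial identity reads
\[
 \frac d{dt}\int\ip{iv}{x\cdot\nabla v}\,dx=2\|\nabla v\|_2^2+2\int\ip W{x\cdot\nabla v+v}\,dx.
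\]
The first term of $W$ is $O(\Psi^2|v|)$. We have $r\Psi^2\lec R$ on $B_{4R}$ and $\|\Psi v\|_2^2\lec\|v\|_2\|v\|_{H^1}$. The other terms are supported in $\Sigma$, where $|\nabla\delta_s|^2\lec e(t+s)+e(t)+|\delta_s|^2$. By the Cauchy-Schwarz inequality and \eqref{dL2},
\begin{equation}\label{dH1}
 \int_I\|\delta_s\|_{H^1(B_{2R})}^2dt\lec(R^2\tau+R^{-20})G_0+C_R\lec R^{-9}G_0+C_R\qquad(0\le s\le\tau).
\end{equation}

Now we regularize in time. Fix $0\le\sigma\in C_0^\infty(0,1)$ with integral $1$. Denote $a_\tau(t):=\int\sigma(s)a(t+\tau s)\,ds$, and let $u:=\psi_\tau$. Then
\begin{equation}\label{equ}
 Lu=-i\p_tu+(h\psi)_\tau,\qquad\p_tu=-\frac1\tau\int\sigma'(s)\delta_{\tau s}\,ds.
\end{equation}
By elliptic regularity, $u$ satisfies the assumptions of Lemma \ref{approx}, with $F=\NL(\psi)_\tau-\NL(u)$. Moreover $\sup_t\int_{B_{2R}}Z(u)\le C_R$, by \eqref{bounds} and \eqref{equ}.

The functions $v_s:=\psi(t+s)-u(t)$, $0\le s\le\tau$, are averages of differences $\delta_s-\delta_{s'}$, so they also satisfy \eqref{dH1}. We have
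\begin{equation}\label{comp}
 \big|e(u)^{1/2}-e(\psi)^{1/2}\big|\lec|\nabla v_0|+\Psi|v_0|.
\end{equation}
For $r\ge1$, $Z(u)\lec|Lu|^2+e(u)$. So \eqref{dL2}--\eqref{comp} give
\begin{equation}\label{shell}
 \int_I\int_{B_{2R}\setminus B_R}Z(u)\lec(\tau^{-1}R^{-20}+R^{-9})G_0+C_R\lec R^{-9}G_0+C_R.
\end{equation}
The forcing $F$ is an average of the functions $F_s:=\NL(\psi(t+s))-\NL(u)$, which satisfy
\[
 |F_s|\lec\Psi^2|v_s|,\qquad|\nabla F_s|\lec\Psi^2|\nabla v_s|+\Psi|v_s||\nabla\psi(t+s)|.
\]
The radial Sobolev inequality gives $r^{1/2}|v_s|\lec\|v_s\|_{H^1(B_{2R})}$ on $B_{2R}$. With \eqref{bounds}, we obtain
\[
 \|F_s\|_{L^2(B_{2R})}+\|r\nabla F_s\|_{L^2(B_{2R})}\lec R\|v_s\|_{H^1(B_{2R})},
\]
and therefore
\begin{equation}\label{force}
 \int_I\int_{B_{2R}}\big(|F|^2+r^2|\nabla F|^2\big)\lec R^{-7}G_0+C_R.
\end{equation}

Inserting \eqref{shell} and \eqref{force} into Lemma \ref{approx}, and using \eqref{comp} once more, we arrive at
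\[
 G_0\le G(R)\le CR^{-1}G_0+C_R,
\]
with $C=C(n,E_0)$. We fix $R\ge2C$. Since $G_0$ is finite, it follows that $G_0\lec1$ uniformly in $I$. This proves (i). With \eqref{ext1}, it also gives
\begin{equation}\label{errors}
 \int_\R\int_{R_0}^\infty\big(r^{-3/2}e+r^{-1}m^2\big)r\,dr\,dt\lec1.
\end{equation}

For (ii), define
\[
 \gamma(t):=\int\phi(t,r)\,\sigma(r-R_0)\,dr,\qquad a_R(t):=\Big(\int_{B_R}e(t)\,dx\Big)^{1/2},
\]
where now $R\ge R_0+1$ is arbitrary. By (i), $a_R\in L^2\cap L^\infty(\R)$. From $\p_t\phi=\mu/\rho$, the formula for $\mu$ in \eqref{basic} and one integration by parts, we see that $\gamma\in C^1$ and $|\dot\gamma|\lec a_R$.

We have $|w(t,R_0)-e^{i\gamma(t)}|\lec a_R(t)$. Integrating $|w'|=|\D\psi|/f$ from $R_0$ and using the monotonicity of $f$, we get
\[
 |\psi-e^{i\gamma}V|\le C_R\Psi\,a_R\qquad\text{on }B_R.
\]
Since $\D(\psi-e^{i\gamma}V)=\D\psi$, \eqref{gs} then yields $\|\psi-e^{i\gamma}V\|_{H^1(B_R)}\le C_Ra_R$. This is the first claim of (ii).

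The function $t\mapsto\|\psi(t)-e^{i\gamma(t)}V\|_{L^2(B_R)}$ is square integrable. It is also uniformly continuous, by \eqref{diff} with $\fy=1$. So it tends to zero as $t\to\pm\infty$. Interpolation with the $H^1$ bound gives convergence in $H^s(B_R)$ for $s<1$, and hence $h(t)\to0$ in $L^p(B_R)$ for $p<\infty$. Outside $B_R$ we have $\int|h|^p\,dx\le C_pR^{1-p/2}$ by \eqref{bounds}. This proves \eqref{conv}.

For (iii), by time reversal it suffices to consider $t\ge1$. Constants may now depend on $c$. Fix $c<c'<\sqrt2$ and a smooth nondecreasing $\alpha$ such that $\alpha(s)=s$ for $s\le c$ and $\alpha$ is constant for $s\ge c'$. We use \eqref{II} with the moving weight $\beta=\vartheta(r)\alpha(r/t)/r$. Then $\tilde\beta\lec1/r$, so the functional $\mathcal P(t)$ on the left of \eqref{II} is bounded. Including the term from $\p_t\beta$, we find
\[
 \frac{d\mathcal P}{dt}\ge\frac1t\int\vartheta\,\alpha'(r/t)\Big[P-\frac rt\Big(\frac\eta\rho-\frac m2\Big)j\Big]r\,dr-C\int_{R_0}^\infty\big(r^{-3/2}e+r^{-1}m^2\big)r\,dr.
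\]
We have $|\eta j/\rho|\le(2^{-1/2}+Cr^{-1/2})P$, and $|mj|\le\epsilon P+C_\epsilon m^2$ for any $\epsilon>0$. On the support of $\alpha'(r/t)$ we have $r/t\le c'$, so the bracket is at least
\[
 \tfrac12\big(1-c'/\sqrt2\big)P-C\big(r^{-1/2}e+m^2\big).
\]
Since $1/t\le c'/r$ there, all the negative terms are integrable in time by \eqref{errors}. Integrating over $t\ge1$, and using (i) for $r\le2R_0$, we obtain \eqref{cone}.
\myendproof

\end{document}
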